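\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\e}{\eqref}
\newcommand{\ve}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title[Asymptotics of orthogonal polynomials]{Semiclassical asymptotics of orthogonal polynomials with coefficients of square summable variation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42C05, 47B36, 39A70, 42A20}
\keywords{Jacobi matrices, long-range perturbations, orthogonal polynomials, almost everywhere asymptotics, nonlinear Carleson problem}

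\begin{abstract}
We study orthonormal polynomials $P_n$ whose recurrence coefficients tend to $1/2$ and $0$. Semiclassical asymptotic formulas for $P_n$ are known when the differences of the coefficients are summable. We determine what remains of these formulas when the differences are only square summable. This condition is necessary and sufficient for the formula off the spectrum. On $(-1,1)$ it gives the formula in the mean, and almost everywhere up to a slowly varying correction of the phase. In particular, $P_n(\lambda)$ is bounded for almost every $\lambda$. The correction tends to zero almost everywhere if the squared differences are summable with the weight $\ln n$, and this weight is optimal. The main tool is a nonlinear version of Carleson's maximal inequality, which also applies to the whole Szeg\H{o} class on the unit circle.
\end{abstract}

\maketitle

\section{Introduction}

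\subsection{Jacobi operators and orthogonal polynomials}

Given $a_n>0$ and $b_n\in\mathbb R$, $n\ge0$, consider the equation
\begin{equation}\label{rec}
a_{n-1}u_{n-1}+b_nu_n+a_nu_{n+1}=zu_n,\qquad n\ge0,
\end{equation}
where $a_{-1}=1/2$. Its solution with $u_{-1}=0$, $u_0=1$ is denoted $P_n(z)$. The polynomials $P_n$ are orthonormal with respect to the spectral measure $\rho$ of the Jacobi operator $J$ defined by the left-hand side of \e{rec}. We write $w$ for the density of the absolutely continuous part of $\rho$. Throughout the paper
\begin{equation}\label{comp}
a_n\to1/2,\qquad b_n\to0,
\end{equation}
so that the essential spectrum of $J$ is $[-1,1]$.

\subsection{Statement of the problem}

Let $\theta(z)=\arccos z$ and $\zeta(z)=e^{-i\theta(z)}=z-\sqrt{z^2-1}$ for $\Im z\geq0$; real points are understood as limits from above. Put
\begin{equation}\label{ans}
z_n=\frac{z-b_n}{2\sqrt{a_{n-1}a_n}},\quad \theta_n=\theta(z_n),\quad \zeta_n=\zeta(z_n),\quad q_n(z)=\zeta_0\cdots\zeta_{n-1},
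\end{equation}
and $\varphi_n(\lambda)=\Re(\theta_0+\dots+\theta_{n-1})$ for real $z=\lambda$. D.~R.~Yafaev \cite{Y} (see also the earlier paper \cite{MNT}) considered coefficients of bounded variation,
\begin{equation}\label{BV}
\sum_n\big(|a_{n+1}-a_n|+|b_{n+1}-b_n|\big)<\infty .
\end{equation}
He proved that
\begin{equation}\label{off}
\lim_{n\to\infty}q_n(z)P_n(z)=\frac{F(z)}{2\sqrt{z^2-1}},\qquad z\notin\spec J,
\end{equation}
where $F$ is the Jost function, and that
\begin{equation}\label{on}
P_n(\lambda)=(2/\pi)^{1/2}(1-\lambda^2)^{-1/4}w(\lambda)^{-1/2}\sin\big(\varphi_n(\lambda)+\eta(\lambda)\big)+o(1)
\end{equation}
for $\lambda\in(-1,1)$, where $\eta(\lambda)=\arg F(\lambda+i0)$. In \cite{Y} the denominator of $z_n$ is $2a_n$. Under \e{BV} this changes $q_n$ by a convergent factor only, but in general the symmetric form \e{ans} is needed (Remark~\ref{symm}).

We replace \e{BV} by the much weaker condition
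\begin{equation}\label{L2}
\sum_n\big(|a_{n+1}-a_n|^2+|b_{n+1}-b_n|^2\big)<\infty .
\end{equation}
It allows arbitrarily slow decay and includes all Hilbert--Schmidt perturbations of the free operator. Our results are the following.

\begin{enumerate}[(i)]
\item Relation \e{off} holds locally uniformly, with $F\neq0$, if and only if \e{L2} holds (Theorem~\ref{complex}).

\item Under \e{L2}, all solutions of \e{rec} are bounded for almost every $\lambda\in(-1,1)$, and \e{on} holds almost everywhere with $\eta$ replaced by phases $\eta_n$ such that $\eta_{n+1}-\eta_n\to0$ and $\eta_n\to\eta$ in measure (Theorem~\ref{main}). Formula \e{on} itself holds in $L^2((-1,1);w\,d\lambda)$ (Theorem~\ref{mean}).

\item Formula \e{on} holds almost everywhere if
\begin{equation}\label{LOG}
\sum_{n\ge1}\big(|a_{n+1}-a_n|^2+|b_{n+1}-b_n|^2\big)\ln n<\infty
\end{equation}
(Theorem~\ref{phase}). If $\ln n$ is replaced by any nondecreasing weight $W_n>0$ with $\liminf W_n/\ln n=0$, then \e{on} can fail at every $\lambda\ne0$ (Theorem~\ref{sharp}).
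\end{enumerate}

Condition \e{L2} cannot be relaxed in (ii) to any $\ell^p$ condition with $p>2$. Indeed, for $a_n=1/2$ and a sufficiently sparse sequence $b_n\to0$ outside $\ell^2$, the spectrum is purely singular \cite{KLS}. Exceptional sets of measure zero are also unavoidable, because \e{LOG} permits embedded eigenvalues.

\subsection{Scheme of the approach}

The proof has four steps.

a. In Sect.~2 we transform \e{rec} into a recurrence of Szeg\H{o} type. Its coefficients are square summable and depend analytically on $z$. Cutting a block of this recurrence at an index $k$ produces two reflection coefficients, $s_k$ on the left and $r_k$ on the right.

b. The entropy of the block splits as $H=L_k+M_k+E_k$. Here $H$ is harmonic in $z$, the functions $L_k$ and $M_k$ are superharmonic and monotone in $k$, and $E_k$ controls the harmonic function $R_k=s_k+\overline{r_k}$. Following a Brownian path, we show in Sect.~3.2 that only a few essentially different indices $k$ can make $R_k$ large. This takes the place of the orthogonality of wave packets in the linear theory.

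c. Where $R_k$ is small, $s_k$ oscillates little outside an exponentially small set. Together with step b, this yields a weak type estimate for $\sup_k|s_k|$ (Theorem~\ref{max}), which controls the amplitude of $P_n$.

d. The phase is controlled in Sect.~3.4 by a Christoffel--Darboux identity and a stopping time. Asymptotic formulas are derived in Sect.~4, and the counterexample is constructed in Sect.~5.

Below $C$ and $c$ denote positive constants that may change from line to line, and $|X|$ is the Lebesgue measure of a set $X$.

\subsection{Related research}

Asymptotics under $\ell^1$ conditions on higher differences were found by \'Swiderski and Trojan \cite{ST}. Christ and Kiselev \cite{CK} proved almost everywhere WKB asymptotics for Schr\"odinger operators with $V'\in L^p$, $p<2$; their method does not reach $p=2$ \cite{MTT2}. Under conditions of the type \e{L2}, preservation of the absolutely continuous spectrum is due to Denisov \cite{D09}; see also \cite{KS,LL}. The complex estimates of Sect.~2 and the sufficiency in (i) are close to his arguments. For the case where $q_n$ is replaced by $\zeta^n$, a criterion analogous to (i) was found by Damanik and Simon \cite{DS}.

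Statement (ii) belongs to the nonlinear Carleson problem of Muscalu, Tao and Thiele, who solved its Cantor group model \cite{MTT1}. For Dirac systems the problem was studied by Poltoratski \cite{P24}. His subsequent paper \cite{P26} regards the general case as open and proves convergence of the modulus for $L^2$ potentials with bounded $L^1$ norms on dyadic intervals. Denisov \cite{D26} showed that, on the unit circle, the phase can diverge everywhere for square summable coefficients, and asked whether the reflection coefficient nevertheless converges. Corollary~\ref{circle} answers this affirmatively for sequences on the half-line. We do not use the results of these papers. For convergence of the phase on the circle, the Menshov--Rademacher theorem gives the weight $\ln^2n$; see \cite{BN,D26}.

The organization of Sect.~3.3 by levels, with exponential estimates and changes of frequency, is that of Carleson \cite{C}, adapted to a nonlinear model in \cite{MTT1}. The function $E_k$ is akin to the entropy of Bessonov and Denisov \cite{BD}. The counting argument of Sect.~3.2 appears to be new. Sect.~3.4 adapts the method of Kolmogorov, Seliverstov and Plessner \cite[Ch.~XIII]{Z}. The example in Sect.~5 is a quantitative version of the mechanism found in \cite{MTT2,D26}.

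\section{A recurrence of Szeg\H{o} type}

Here we diagonalize \e{rec} approximately and study the resulting transfer matrices. Conditions \e{comp} and \e{L2} are assumed in Sect.~2 and~3.

\subsection{Ansatz}

We use the notation $f^\#(z)=\overline{f(\bar z)}$ and
\[
\delta_n=|a_n-a_{n-1}|+|a_{n+1}-a_n|+|b_{n+1}-b_n|,\qquad \ve_{m,n}^2=\sum_{k=m}^{n-1}\delta_k^2 .
\]
The function $\theta(z)$ is analytic in the plane cut along $(-\infty,-1]$ and $[1,\infty)$. Let $K$ be a compact subset of this cut plane, symmetric with respect to $\mathbb R$. It may meet the edges of the cuts but not the points $\pm1$.

By \e{rec}, the vectors $\sqrt{a_{n-1}}(u_n,u_{n-1})^\top$ are propagated by the matrices
\[
T_n=\begin{pmatrix}2\cos\theta_n&-\sqrt{a_{n-1}/a_n}\\ \sqrt{a_n/a_{n-1}}&0\end{pmatrix}.
\]
Put
\[
S(\theta)=\frac1{\sqrt{\sin\theta}}\begin{pmatrix}e^{i\theta/2}&-e^{-i\theta/2}\\ e^{-i\theta/2}&-e^{i\theta/2}\end{pmatrix},\qquad \mathsf X=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
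\]

\begin{lemma}\label{red}
For $z\in K$ and $n\ge n_0(K)$, we have $S(\theta_{n+1})T_nS(\theta_n)^{-1}=e^{i\psi_n}G_n$, where
\begin{equation}\label{G}
G_n=(1-\gamma_n\gamma_n^\#)^{-1/2}\begin{pmatrix}1&\gamma_n\\ \omega_n\gamma_n^\#&\omega_n\end{pmatrix},\qquad \omega_n=e^{-2i\psi_n}.
\end{equation}
The functions $\gamma_n$ and $\psi_n=\psi_n^\#$ are analytic, and $\gamma_n=O(\delta_n)$, $\psi_n=\theta_n+O(\delta_n^2)$ uniformly on $K$.
\end{lemma}

\begin{proof}
Note that $S(\theta)^{-1}=S(\theta)/(2i)$ and
\[
T_n=\begin{pmatrix}2\cos\theta_n&-1\\1&0\end{pmatrix}+\big(\sqrt{a_n/a_{n-1}}-1\big)\mathsf X+O(\delta_n^2).
\]
Conjugation by $S(\theta_n)$ takes the first matrix to $\diag(e^{i\theta_n},e^{-i\theta_n})$, and takes $\mathsf X$ to a matrix with zero diagonal. Since $\theta_{n+1}-\theta_n=O(\delta_n)$, the matrix $S(\theta_{n+1})S(\theta_n)^{-1}$ has off-diagonal entries $O(\delta_n)$ and diagonal entries
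\[
\frac{\sin((\theta_n+\theta_{n+1})/2)}{\sqrt{\sin\theta_n}\sqrt{\sin\theta_{n+1}}}=1+O(\delta_n^2).
\]
Moreover, $S(\theta_n)^\#=\mathsf XS(\theta_n)$ and $T_n^\#=T_n$. Hence the product in the lemma has the form $\left(\begin{smallmatrix}\mu&\nu\\ \nu^\#&\mu^\#\end{smallmatrix}\right)$, with $\mu=e^{i\theta_n}(1+O(\delta_n^2))$, $\nu=O(\delta_n)$ and $\mu\mu^\#-\nu\nu^\#=1$. It remains to set $\gamma_n=\nu/\mu$ and $e^{i\psi_n}=\mu(1+\nu\nu^\#)^{-1/2}$.
\end{proof}

For a solution $u_n$ of \e{rec}, define
\begin{equation}\label{xi}
\xi_n=\begin{pmatrix}U_n\\V_n\end{pmatrix}=\exp\Big(-i\sum_{k=n_0}^{n-1}\psi_k\Big)\sqrt{a_{n-1}}\,S(\theta_n)\begin{pmatrix}u_n\\u_{n-1}\end{pmatrix}.
\end{equation}
Then $\xi_{n+1}=G_n\xi_n$. Since $\sum|\psi_k-\theta_k|$ converges uniformly, for $\Im z\geq 0$ we have
\begin{equation}\label{FU}
q_n(\zeta_n^{-1}u_n-u_{n-1})=\chi_nU_n,
\end{equation}
where the factors $\chi_n(z)$ converge uniformly to a continuous function without zeros. If $z\in(-1,1)$ and the solution $u$ is real and nontrivial, then $|U_n|=|V_n|\ne0$.

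\subsection{Transfer matrices}

Fix $\lambda_0\in(-1,1)$ and a small $d>0$. Let $I=[\lambda_0-d,\lambda_0+d]$, let $\cO$ be the disc $|z-\lambda_0|\le200d$, and let $\cO_+=\cO\cap\{\Im z\ge0\}$. We write $z=x+iy$. For $n\ge n_0$, in a fixed neighborhood of $\cO$,
\begin{equation}\label{ax}
\begin{gathered}
|\gamma_n|\le C\delta_n,\qquad \omega_n\omega_n^\#=1,\qquad e^{-Cy}\le|\omega_n|\le e^{-cy}\quad(y\ge0),\\
\omega_n\to\omega\ \text{ uniformly, where $\omega$ is univalent.}
\end{gathered}
\end{equation}
Indeed, $\omega=e^{-2i\theta}$. The function $\ln|\omega_n|=2\Im\psi_n$ vanishes for $y=0$, and its derivative in $y$ tends to $2\Re\theta'<0$.

Until the end of Sect.~3 we use only the form \e{G} of $G_n$, analyticity, \e{ax} and $\{\delta_n\}\in\ell^2$. Constants may depend on these data, and $n_0$ is taken as large as needed.

\begin{lemma}\label{step}
Let $z\in\cO_+$ and $|s|<1$. Let $U,V$ be the components of either the column $G_n(1,s)^\top$ or the row $(1,s)G_n$. Then
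\[
|U|^2-|V|^2\ge e^{-C_0\delta_n^2y}(1-|s|^2)^{1-cy}.
\]
\end{lemma}

\begin{proof}
We have $\gamma_n^\#=\bar\gamma_n+O(\delta_ny)$. Replacing $\gamma_n^\#$ by $\bar\gamma_n$ changes $|U|^2-|V|^2$ by $O(\delta_ny(|s|+\delta_n))$. After this replacement it equals
\[
1-|s|^2+(1-|\omega_n|^2)\frac{|s+\bar\gamma_n|^2}{1-|\gamma_n|^2}\qquad\text{or}\qquad 1-|\omega_ns|^2,
\]
respectively. Using \e{ax} and $|s+\bar\gamma_n|^2\ge|s|^2/2-|\gamma_n|^2$, we get in both cases
\[
|U|^2-|V|^2\ge1-|s|^2+c_1y|s|^2-C\delta_n^2y\ge e^{-C_0\delta_n^2y}\big(1-|s|^2+cy|s|^2\big).
\]
The last inequality follows by splitting $\delta_n^2y=\delta_n^2y(1-|s|^2)+\delta_n^2y|s|^2$, since $\delta_n$ is small. Finally, $(1-cy)(1-|s|^2)+cy\ge(1-|s|^2)^{1-cy}$.
\end{proof}

For $n_0\le m\le n$, write
\[
G_{m,n}=G_{n-1}\cdots G_m=A_{m,n}\begin{pmatrix}1&r_{m,n}\\ s_{m,n}&*\end{pmatrix},\qquad H_{m,n}=\ln|A_{m,n}|^2+C_0y\,\ve_{m,n}^2 .
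\]
Lemma~\ref{step} and induction show that $A_{m,n}\ne0$, $|s_{m,n}|<1$ and $|r_{m,n}|<1$ on $\cO_+$. Thus $H_{m,n}$ is harmonic. It follows from \e{G} that
\begin{equation}\label{sym}
\det G_{m,n}=\omega_m\cdots\omega_{n-1},\qquad G_{m,n}^\#=(\det G_{m,n})^{-1}\mathsf XG_{m,n}\mathsf X .
\end{equation}
In particular, $|r_{m,n}|=|s_{m,n}|$ and $|A_{m,n}|^{-2}=1-|s_{m,n}|^2$ on the real axis. Multiplying the matrices, we find
\begin{equation}\label{mult}
A_{m,n}=A_{m,k}A_{k,n}(1+r_{k,n}s_{m,k}),\qquad m\le k\le n.
\end{equation}

Now fix a block $n_0\le m<N$. For $m\le k\le N$, put $s_k=s_{m,k}$, $r_k=r_{k,N}$, $H=H_{m,N}$ and
\[
L_k=H_{m,k}+\ln(1-|s_k|^2),\qquad M_k=H_{k,N}+\ln(1-|r_k|^2),\qquad R_k=s_k+\overline{r_k},
\]
\[
E_k=\ln\frac{|1+r_ks_k|^2}{(1-|r_k|^2)(1-|s_k|^2)}=\ln\Big(1+\frac{|R_k|^2}{(1-|r_k|^2)(1-|s_k|^2)}\Big).
\]

\begin{lemma}\label{entropy}
On $\cO_+$ the functions $L_k$, $M_k$ are nonnegative and superharmonic. The first is nondecreasing and the second is nonincreasing in $k$. Moreover,
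\begin{equation}\label{split}
H=L_k+M_k+E_k,\qquad \ln(1+|R_k|^2)\le E_k\le H,\qquad y\sum_{m<k<N}E_k\le CH .
\end{equation}
\end{lemma}

\begin{proof}
The function $\ln(1-|f|^2)$ is superharmonic if $f$ is analytic and $|f|<1$. We have $L_m=M_N=0$, and Lemma~\ref{step} gives
\[
L_{k+1}-L_k\ge-cy\ln(1-|s_k|^2),\qquad M_k-M_{k+1}\ge-cy\ln(1-|r_{k+1}|^2).
\]
The identity in \e{split} follows from \e{mult}, and the bounds on $E_k$ are then clear. Since $\ln|1+rs|^2\le|r|^2+|s|^2$, we also have
\[
E_k\le-2\ln(1-|r_k|^2)-2\ln(1-|s_k|^2).
\]
Hence $cy\sum E_k\le2(L_N+M_m)\le4H$.
\end{proof}

Taking $k=m$ and $k=N$, and using the first formula in \e{sym}, we see that on $\cO_+$, for all $m\le n$,
\begin{equation}\label{basic}
|r_{m,n}|^2,\ |s_{m,n}|^2\le H_{m,n},\qquad |A_{m,n}|\ge c,\qquad \|G_{m,n}\|\le C|A_{m,n}| .
\end{equation}

\subsection{Estimates for a single block}

For $x\in I$ and $0\le y\le d$, define the truncated cone
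\[
\Gamma(x,y)=\{z:\ |\Re z-x|\le2\Im z,\ \ y/2\le\Im z\le10d\}.
\]
Put $z_*=\lambda_0+50id$.

\begin{lemma}\label{weak}
For a suitable branch of the logarithm,
\begin{equation}\label{bulk}
H_{m,n}+|\ln A_{m,n}|\le C\ve_{m,n}^2/y\quad\text{on }\cO_+ .
\end{equation}
For $0<\tau\le1$, we have $H_{m,n}+|\ln A_{m,n}|\le\tau^2$ on $\Gamma(x,0)$ for all $x\in I$ outside a set of measure at most $C\tau^{-2}\ve_{m,n}^2$.
\end{lemma}

\begin{proof}
The recurrence
\[
s_{m,k+1}=\omega_k\,\frac{s_{m,k}+\gamma_k^\#}{1+\gamma_ks_{m,k}}
\]
gives $|s_{m,k+1}|\le e^{-cy}(|s_{m,k}|+C\delta_k)$. By Young's inequality, $\sum_{k<n}|s_{m,k}|^2\le C\ve_{m,n}^2/y^2$. Now \e{bulk} follows from the Schwarz inequality and the formula
\[
A_{m,n}=\prod_{k=m}^{n-1}(1-\gamma_k\gamma_k^\#)^{-1/2}(1+\gamma_ks_{m,k}).
\]

The function $f=2\ln A_{m,n}-iC_0\ve_{m,n}^2(z-\lambda_0)$ has real part $H_{m,n}\ge0$. For $t>0$, the nonnegative harmonic function $\Re\big(f/(f+t)\big)$ is at least $1/2$ where $|f|\ge t$, and it is at most $C\ve_{m,n}^2/t$ at $z_*$. Apply to it the Hardy--Littlewood weak type inequality for nontangential maximal functions of positive harmonic functions. We obtain $|\{x:\sup_{\Gamma(x,0)}|f|\ge t\}|\le C\ve_{m,n}^2/t$. This proves the second assertion, which is trivial unless $\ve_{m,n}\le c\tau$.
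\end{proof}

We call a solution $\xi_n=G_{n_0,n}\xi_{n_0}$ \emph{admissible} if it is continuous on $\cO_+$ and $|U_n|=|V_n|\neq0$ on $I$. For such solutions
\begin{equation}\label{ratio}
U_n/U_m=A_{m,n}(1+r_{m,n}V_m/U_m)\quad\text{on }I.
\end{equation}

\begin{lemma}\label{subseq}
Let $\xi_n$ be admissible, and let $m_k$ be an increasing sequence such that $\sum_k2^k\ve_{m_k,m_{k+1}}^2<\infty$. For almost every $x\in I$, the functions $U_{m_k}$ converge uniformly on the segment $[x,x+id]$, and the limit at $x$ is not zero.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{weak} with $\tau=2^{-k/2}$ and the Borel--Cantelli lemma. For almost every $x$ and large $k$, the first row of $G_{m_k,m_{k+1}}$ is $(1,0)+O(2^{-k/2})$ on the segment. By \e{basic}, the first rows $\varrho_k$ of $G_{n_0,m_k}$ satisfy $\|\varrho_{k+1}-\varrho_k\|\le C2^{-k/2}\|\varrho_k\|$. Hence they converge uniformly, and so do $U_{m_k}=\varrho_k\xi_{n_0}$. At the point $x$ we have $U_{m_{k+1}}/U_{m_k}=1+O(2^{-k/2})$ by \e{ratio}, so the limit is not zero.
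\end{proof}

\section{Maximal estimates}

In Sect.~3.1--3.3 we work with a fixed block $[m,N]$, put $\ve=\ve_{m,N}$, and keep the notation of Lemma~\ref{entropy}. Constants do not depend on the block or on the auxiliary parameters introduced below.

\subsection{Oscillation of the reflection coefficients}

We need Lavrentiev's theorem \cite{JK}, \cite[Ch.~VII]{GM} in the following form. Let $\mathcal D$ be a bounded chord-arc domain, and let the distance from $z'\in\mathcal D$ to $\partial\mathcal D$ be comparable to the diameter of $\mathcal D$. If a subset of $\partial\mathcal D$ has harmonic measure $t$ at $z'$, then its length is at most $Ct^c$ times the length of $\partial\mathcal D$. Here $C$ and $c$ depend only on the chord-arc and comparability constants.

For $p\in[m,N]$, $Y\in(0,d]$ and $\sigma,T>0$, let $\cB(p,Y,\sigma,T)$ be the set of all $x\in I$ for which there exists $y\in(0,Y]$ with
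\[
|R_p|\le\sigma\ \text{ on }\Gamma(x,y)\qquad\text{and}\qquad|s_p(x+iy)-s_p(x+iY)|>T\sigma .
\]
This set is a countable union of compact sets. Since $s_m=0$ and $R_N=s_N$,
\begin{equation}\label{ends}
\cB(m,Y,\sigma,T)=\cB(N,Y,\sigma,T)=\emptyset\qquad\text{if }T\ge2 .
\end{equation}
Let $\cP(z,x)=\pi^{-1}|z-x|^{-2}\Im z$ be the Poisson kernel.

\begin{lemma}\label{tree}
If $\Im z\ge Y$, then $\int_{\cB(p,Y,\sigma,T)}\cP(z,x)\,dx\le Ce^{-cT}$.
\end{lemma}

\begin{proof}
It suffices to show that the part of $\cB$ in any interval $I'$ of length $Y$ has measure at most $Ce^{-cT}Y$. Both functions $g=s_p-r_p$ and $g=i(s_p+r_p)$ are analytic and satisfy $|\Im g|\le|R_p|$. So we may fix one of them and consider the set $\cB'$ of $x\in I\cap I'$ such that, for some $y\le Y$,
\[
|\Im g|\le\sigma\ \text{ on }\Gamma(x,y),\qquad|g(x+iy)-g(x+iY)|>T\sigma .
\]
Interior estimates give $|g'(z)|\le C\sigma/\Im z$ on the smaller cone $|\Re z-x|\le\Im z$, $y\le\Im z\le5d$.

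By the Vitali lemma, we can choose finitely many such pairs $(x_j,y_j)$ so that the intervals $[x_j-3y_j,x_j+3y_j]$ are disjoint and $\sum y_j\ge c|\cB'|$. The polygon
\[
\mathcal D=\bigcup_j\{z:\ y_j+|\Re z-x_j|<\Im z<5Y\}
\]
is bounded by a horizontal segment and a graph with slopes $\pm1$. It is a chord-arc domain with an absolute constant and with perimeter at most $CY$. It contains a disc of radius $Y/2$ about the point $z'$ at height $3Y$ over the center of $I'$.

By disjointness, $\partial\mathcal D$ contains the arcs
\[
\Sigma_j=\{u+i(y_j+|u-x_j|):\ |u-x_j|\le y_j\}.
\]
The bound on $g'$ shows that $|g-g(z')|\ge(T-C)\sigma$ on $\Sigma_j$. Since $|\Im g|\le\sigma$ on $\overline{\mathcal D}$, the harmonic function $\Re\cosh\big((g-\Re g(z'))/\sigma\big)$ is positive there. It is at most $1$ at $z'$ and at least $ce^T$ on every $\Sigma_j$. Thus $\bigcup\Sigma_j$ has harmonic measure at most $Ce^{-T}$ at $z'$. Lavrentiev's theorem gives $\sum y_j\le Ce^{-cT}Y$.
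\end{proof}

The next lemma allows us to pass from one index to another.

\begin{lemma}\label{change}
Let $x\in I$, $0<h\le d$, $0<\tau\le1/2$, and let $p,p'\in[m,N]$ satisfy $|p-p'|\le1/h$. Suppose that $H\le\tau^2$ at $x+ih$. Suppose also that $|s_p|,|s_{p'}|\le\tau$ at the three points $x+ih$, $x+iy_1$, $x+iy_2$, where $0<y_1\le y_2\le h/8$. Then
\[
|s_{p'}(x+iy_1)-s_{p'}(x+iy_2)|\le C|s_p(x+iy_1)-s_p(x+iy_2)|+C\tau y_2/h .
\]
\end{lemma}

\begin{proof}
We prove, for $p<p'$, this inequality together with the one in which $p$ and $p'$ are interchanged. Write
\[
G_{p,p'}=\begin{pmatrix}A&B\\B_1&A_1\end{pmatrix},\qquad \widetilde H=H_{p,p'} .
\]
At $x+ih$ we have $H_{m,p'}=L_{p'}-\ln(1-|s_{p'}|^2)\le3\tau^2$. By \e{mult} and \e{basic}, at this point
\[
\widetilde H\le H_{m,p'}-2\ln|1+r_{p,p'}s_p|\le3\tau^2+4\tau\widetilde H^{1/2},
\]
so $\widetilde H(x+ih)\le25\tau^2$. The function $\widetilde H$ is nonnegative and harmonic in the upper half-disc of radius $2h$ about $x$. Hence its area mean over the upper half-disc of radius $h$ is at most $C\tau^2$. There, by \e{basic},
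\[
\ln\|G_{p,p'}\|\le C+\widetilde H/2,\qquad|B|^2+|B_1|^2\le2|A|^2\widetilde H .
\]
Also $|\det G_{p,p'}|\ge c$ there, because $(p'-p)h\le1$. So \e{sym} gives $\|G_{p,p'}(\bar z)\|\le C\|G_{p,p'}(z)\|$ and $|B_1(\bar z)|\le C|B(z)|$.

Subharmonicity of $\ln\|G_{p,p'}\|$ now yields $\|G_{p,p'}\|\le C$ for $|z-x|\le h/2$. Subharmonicity of $|B_1|^2$ then yields $|B_1|\le C\tau$ for $|z-x|\le h/4$. By Cauchy's estimates, $\|G_{p,p'}'\|\le C/h$ and $|B_1'|\le C\tau/h$ for $|z-x|\le h/8$.

We have $s_{p'}(z)=\mathcal M_z(s_p(z))$, where $\mathcal M_z(s)=(B_1+A_1s)/(A+Bs)$. If $|s|\le\tau$ and $\Im z\ge0$, then $|A+Bs|\ge|A|/2\ge c$. Thus $|\partial_z\mathcal M_z(s)|\le C\tau/h$ for $|z-x|\le h/8$, and
\[
s_{p'}(x+iy_j)=\mathcal M_x(s_p(x+iy_j))+O(\tau y_2/h),\qquad j=1,2 .
\]
Since $|\det G_{p,p'}(x)|=1$, the map $\mathcal M_x$ is bi-Lipschitz on $|s|\le1/2$ with a uniform constant. Both inequalities follow.
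\end{proof}

\subsection{Selection of indices}

The following assertion is the central step. Fix $\sigma_0\in(0,1/2]$ and put
\[
\sigma_l=2^{-l}\sigma_0,\qquad \cB_l(p,Y)=\cB(p,Y,2\sigma_l,2^{1+l/2}),\qquad l\ge0 .
\]

\begin{lemma}\label{select}
There is a set $X\subset I$ with $|X|\le C\ve^2/\sigma_0^2$ such that every $x\in I\setminus X$ has the following properties.
\begin{enumerate}[\rm(i)]
\item On $\Gamma(x,0)$ we have $H\le\sigma_0^2$ and $|R_k|\le2\sigma_0$ for all $k$.
\item Let $l\ge0$ and $0<y\le d$. If $|R_k(z)|>\sigma_l$ for some $z\in\Gamma(x,y)$, then there are $p\in[m,N]$ and $Y\in[y/2,d]$ such that $|p-k|\le C4^l/y$ and $x\notin\cB_l(p,Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (i) follows from Lemma~\ref{weak} and \e{split}. To prove (ii), fix $l$ and put $\beta=c_02^{-l}$, $\Lambda=C_14^l$. The small constant $c_0$ and the large constant $C_1$ are chosen below.

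\emph{Step 1: marks.} Let $y_j=20d(1+\beta)^{-j}$, $j\ge0$. Start a planar Brownian motion at $z_*$, and let $Z_j$ be its first exit point from the rectangle
\[
|\Re z-\lambda_0|<100d,\qquad y_j<\Im z<100d .
\]
These rectangles increase with $j$, and $\Im Z_j\ge y_j$. Superharmonic functions on $\cO_+$ give supermartingales along $Z_j$, and harmonic functions give martingales.

Initially only the indices $m$ and $N$ are marked. At time $j$ we do nothing if $H(Z_j)>3\sigma_0^2$. Otherwise we repeat the following operation as long as possible: mark the least index $k$ such that
\[
E_k(Z_j)\ge\sigma_l^2/8\quad\text{and}\quad|k-p|\ge\Lambda/y_j\ \text{ for all marked }p .
\]
Let $\mathfrak M$ be the random set of pairs $(k,j)$ such that $k$ is marked at time $j$; the initial marks are not included. We claim that
\begin{equation}\label{count}
\mathbb E\,\#\mathfrak M\le C\ve^2/\sigma_l^2 .
\end{equation}

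\emph{Step 2: proof of \e{count}.} For $p<p'$, consider the superharmonic function
\[
\Phi_{p,p'}=M_p+L_{p'}-H+4^{-l}H/48\le2H .
\]
By monotonicity, $M_p+L_{p'}-H\ge-E_k$ for every $k$ between $p$ and $p'$. Together with the last inequality in \e{split}, this gives
\[
M_p+L_{p'}-H\ge-\frac{CH}{(p'-p)\Im z}\qquad\text{if }p'-p\ge2 .
\]
So we can choose $C_1$ in such a way that
\begin{equation}\label{pos}
\Phi_{p,p'}(z)\ge0\qquad\text{whenever }p'-p\ge\Lambda/y_j\text{ and }\Im z\ge y_j/2 .
\end{equation}
For $p<k<p'$, the identity in \e{split} gives
\begin{equation}\label{gain}
\Phi_{p,p'}=\Phi_{p,k}+\Phi_{k,p'}+E_k-4^{-l}H/48 .
\end{equation}

Call a pair $p<p'$ of consecutive marks \emph{long at time $j$} if $p'-p\ge\Lambda/y_j$. Let $\mathcal W_j$ be the sum of $\Phi_{p,p'}(Z_j)$ over the long pairs, after the marking at time $j$ is completed. By \e{pos}, $\mathcal W_j\ge0$. We pass from $\mathcal W_j$ to $\mathcal W_{j+1}$ in three stages.

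First we replace $Z_j$ by $Z_{j+1}$. By superharmonicity, this does not increase the conditional expectation. Next we discard the pairs that are no longer long. Their terms are nonnegative by \e{pos}, since $\Im Z_{j+1}\ge y_j/2$. Finally we insert the new marks. Each of them divides a long pair into two long pairs, and by \e{gain} it decreases the sum by at least
\[
\sigma_l^2/8-3\sigma_0^24^{-l}/48=\sigma_l^2/16 .
\]
Before the marking at time $0$, the expectation of the sum is at most $2\mathbb EH(Z_0)=2H(z_*)$. By \e{bulk} this is at most $C\ve^2$, and \e{count} follows.

\emph{Step 3: the exceptional set.} Put $Y_\iota=\min(y_\iota,d)$ and
\[
\Xi(x)=\mathbb E\sum_{(p,\iota)\in\mathfrak M}\mathbf 1_{\cB_l(p,Y_\iota)}(x)\,\cP(Z_\iota,x).
\]
Lemma~\ref{tree} and \e{count} show that
\begin{equation}\label{Xi}
\int_I\Xi(x)\,dx\le C4^l\exp(-c2^{l/2})\,\ve^2/\sigma_0^2 .
\end{equation}

Suppose that $x$ satisfies (i) and that $|R_k(z)|>\sigma_l$ at some $z\in\Gamma(x,y)$. By Harnack's inequality, $H\le3\sigma_0^2$ in the disc of radius $\Im z/2$ about $z$, and hence $|R_k|\le C\sigma_0$ there. Since $R_k$ is harmonic, for small $c_0$ we have $|R_k|\ge\sigma_l/2$ in the disc of radius $2\beta\Im z$ about $z$. In this disc $E_k\ge\sigma_l^2/8$.

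Choose $j$ with $\Im z\le y_j\le(1+\beta)\Im z$. The last disc contains the segment
\[
\Sigma=\{u+iy_j:\ |u-\Re z|\le\beta\Im z\}.
\]
This segment lies on the lower side of the $j$th rectangle, away from its corners, so $\mathbb P(Z_j\in\Sigma)\ge c\beta y_j$. Also $\cP(\cdot,x)\ge c/y_j$ on $\Sigma$. If $Z_j\in\Sigma$, then after time $j$ there is a mark $p$ with $|p-k|<\Lambda/y_j\le2\Lambda/y$.

Assume that $x\in\cB_l(p,Y_\iota)$ for all $p$ with $|p-k|<\Lambda/y_j$ and all $\iota\le j$. By \e{ends}, the mark just found is not an initial one. Since $\cP(Z_\iota,x)$ is a martingale,
\[
c\beta y_j\le\mathbb P(Z_j\in\Sigma)\le Cy_j\,\mathbb E\sum_{(p,\iota)\in\mathfrak M,\ \iota\le j}\mathbf 1_{\cB_l(p,Y_\iota)}(x)\,\cP(Z_j,x)\le Cy_j\,\Xi(x).
\]
Thus $\Xi(x)\ge c_22^{-l}$ with a constant $c_2>0$. Note that $y/2\le Y_\iota\le d$ for $\iota\le j$. So (ii) holds for this $l$ unless $\Xi(x)\ge c_22^{-l}$. By \e{Xi}, the set of such $x$ has measure at most $C8^l\exp(-c2^{l/2})\ve^2/\sigma_0^2$. It remains to sum over $l$.
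\end{proof}

\subsection{Amplitudes}

We can now prove the maximal inequality. For coefficients $\gamma_n$ independent of $z$ and $\omega_n=e^{iz}$, its linearization is Carleson's weak type inequality.

\begin{theorem}\label{max}
For $m\ge n_0$ and $0<\tau\le1/2$,
\[
\Big|\Big\{x\in I:\ \sup_{n\ge m}|s_{m,n}(x)|>\tau\Big\}\Big|\le\frac C{\tau^2}\sum_{k=m}^\infty\delta_k^2 .
\]
\end{theorem}

\begin{proof}
It suffices to consider $n\le N$ with constants independent of $N$. Let $\sigma_0=c_*\tau$. The small constant $c_*$ and a large constant $Q\ge8$ are chosen at the end, and the constants $C$ do not depend on them. We may assume that $\ve\le\sigma_0$, since otherwise the estimate is trivial. We show that $\max_k|s_k(x)|\le\tau$ for $x$ outside the set $X$ of Lemma~\ref{select}.

Suppose the contrary. By \e{basic} and \e{bulk}, $\max_k|s_k(x+id)|\le C\sigma_0<\tau$. Let $y_*\in(0,d)$ be the largest $y\le d$ with $\max_k|s_k(x+iy)|=\tau$, and let this maximum be attained at $k=n$. Then $|s_k(x+iy)|\le\tau$ for all $k$ and all $y\in[y_*,d]$. For these $y$, put
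\[
e(y)=\max\big\{|R_k(z)|:\ |k-n|\le1/y,\ z\in\Gamma(x,y)\big\}.
\]
This function is nonincreasing and does not exceed $2\sigma_0$. Since $s_n'=\partial_zR_n$,
\begin{equation}\label{Bloch}
|s_n'(x+iy)|\le Ce(y)/y .
\end{equation}
The sets $\Delta_l=\{y\in[y_*,d]:\sigma_l<e(y)\le2\sigma_l\}$ are intervals, and $s_n'(x+iy)=0$ outside their union. Let us estimate the oscillation of $s_n(x+iy)$ on a nonempty $\Delta_l$.

Choose $y'\in\Delta_l$ with $2y'\ge\sup\Delta_l$. There are $k$ with $|k-n|\le1/y'$ and $z\in\Gamma(x,y')$ such that $|R_k(z)|>\sigma_l$. Lemma~\ref{select} provides $p$ and $Y\ge y'/2$ with
\[
x\notin\cB_l(p,Y),\qquad|p-n|\le1/h,\qquad\text{where }h=c4^{-l}y'\le y'.
\]
Divide $\Delta_l$ at the point $2^{-l}h/Q$. On the upper part the ratio of the endpoints is at most $C8^lQ$. By \e{Bloch}, the oscillation there is at most $C\sigma_l(l+\ln Q)$.

Suppose that the lower part is not empty. Then $h>y_*$. For $y$ in this part we have $y\le Y$ and $|p-n|\le1/y$, so $|R_p|\le e(y)\le2\sigma_l$ on $\Gamma(x,y)$. Since $x\notin\cB_l(p,Y)$,
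\[
|s_p(x+iy)-s_p(x+iY)|\le2^{2-l/2}\sigma_0 .
\]
By Lemma~\ref{change}, the oscillation of $s_n$ on the lower part is at most $C2^{-l/2}\sigma_0+C2^{-l}\tau/Q$.

Summing over $l$, we obtain
\[
\tau-C\sigma_0\le|s_n(x+iy_*)-s_n(x+id)|\le C\sigma_0\ln Q+C\tau/Q .
\]
This is a contradiction if we first take $Q$ large and then $c_*$ small.
\end{proof}

\begin{corollary}\label{ampl}
If $\xi_n$ is admissible, then $|U_n(x)|$ has a finite positive limit for almost every $x\in I$.
\end{corollary}

\begin{proof}
By \e{ratio}, $\big|\ln|U_n/U_m|\big|\le C\tau$ whenever $|s_{m,n}|\le\tau\le1/2$. Theorem~\ref{max} shows that, for almost every $x$, $\sup_{n\ge m}|s_{m,n}(x)|\le\tau$ for some $m$. Letting $\tau\to0$ along a sequence, we see that $\ln|U_n(x)|$ is a Cauchy sequence.
\end{proof}

\subsection{Phases}

To control $U_n$ itself, we have to pay a logarithm.

\begin{lemma}\label{KSP}
Let $n_0\le m<N$, $0<\tau\le1$, and $(U_n,V_n)^\top=G_{m,n}(1,\pm1)^\top$. Then
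\[
\Big|\Big\{x\in I:\ \max_{m\le n\le N}|U_n(x)-1|>\tau\Big\}\Big|\le C\tau^{-2}\ve_{m,N}^2\ln N .
\]
\end{lemma}

\begin{proof}
Let $\nu(x)$ be the first $n$ with $|U_n(x)-1|>\tau$, and put $\nu(x)=N$ if there is no such $n\le N$. Then $|U_n|=|V_n|\le3$ for $n\le\nu$. Set $(u_k,v_k)=(U_k,V_k)\mathbf 1_{\{k<\nu\}}$ for $m\le k<N$. Let $\Theta<\infty$ be the best constant in the inequality
\[
\sum_k|(v_k,g)|^2\le\Theta^2\|g\|^2,\qquad g\in L^2(I).
\]
By duality, $\|\sum c_kv_k\|^2\le\Theta^2\sum|c_k|^2$ for all numbers $c_k$.

According to \e{G}, $U_\nu-1=\sum\gamma_kv_k+O(\ve_{m,N}^2)$. Expand $\gamma_k$ in powers of $t=(x-\lambda_0)/d$. The $j$th coefficient is $O(2^{-j}\delta_k)$, so $\|U_\nu-1\|\le C(\Theta+1)\ve_{m,N}$. By Chebyshev's inequality, it suffices to prove that $\Theta^2\le C\ln N$.

Let $\mathsf J=\diag(1,-1)$ and
\[
\mathcal K_k(x,x')=\frac{G_k^\#(x')^\top\mathsf JG_k(x)-\mathsf J}{1-\omega(x)/\omega(x')}.
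\]
The numerator vanishes for $x=x'$, and the denominator is $x-x'$ times an analytic function without zeros. So $\mathcal K_k$ is analytic in both variables. By \e{G}, \e{ax} and Cauchy's estimates, on the bidisc $|t|,|t'|\le2$,
\begin{equation}\label{K}
\mathcal K_k=\begin{pmatrix}O(\delta_k^2)&O(\delta_k)\\O(\delta_k)&1+o(1)\end{pmatrix},\qquad k\to\infty .
\end{equation}
For $x,x'\in I$ and $n=\min(\nu(x),\nu(x'))$, the following sum telescopes:
\[
\sum_k\big(\overline{u_k(x')},\overline{v_k(x')}\big)\mathcal K_k(x,x')\begin{pmatrix}u_k(x)\\v_k(x)\end{pmatrix}=\frac{U_n(x)\overline{U_n(x')}-V_n(x)\overline{V_n(x')}}{1-\omega(x)/\omega(x')}.
\]
Hence it is bounded by $C\min(N,|x-x'|^{-1})$. Multiply it by $\overline{g(x)}g(x')$, where $\|g\|=1$, and integrate over $I\times I$. By the Schur test, the result is $O(\ln N)$.

The entry $1$ in \e{K} contributes $\sum|(v_k,g)|^2$. Expand the other terms in powers of $t$ and $t'$, and use $|(u_k,t^jg)|\le C$ and $\|t^jg\|\le1$. If $n_0$ is large, they contribute at most $\Theta^2/2+C\Theta+C$. Taking the supremum over $g$, we get $\Theta^2\le C\ln N$.
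\end{proof}

\begin{corollary}\label{conv}
If $\sum\delta_n^2\ln n<\infty$ and $\xi_n$ is admissible, then $U_n(x)$ converges for almost every $x\in I$.
\end{corollary}

\begin{proof}
For $m_k=2^{2^k}$ we have $\sum\ve_{m_k,m_{k+1}}^2\ln m_{k+1}<\infty$. By Lemma~\ref{subseq}, $U_{m_k}$ converges almost everywhere. The vector $\xi_{m_k}$ is a combination of $(1,\pm1)^\top$ with coefficients of modulus at most $|U_{m_k}|$. Fix $\tau$. By Lemma~\ref{KSP} and the Borel--Cantelli lemma, for almost every $x$ and all large $k$,
\[
|U_n-U_{m_k}|\le2\tau|U_{m_k}|,\qquad m_k\le n\le m_{k+1}.
\]
Since $\tau$ is arbitrary, $U_n$ converges.
\end{proof}

\section{Orthogonal polynomials}

We return to equation \e{rec} and put
\[
F_n(z)=q_n(z)\big(\zeta_n^{-1}P_n(z)-P_{n-1}(z)\big).
\]

\subsection{Asymptotics in the complex plane}

Under \e{comp}, $P_{n-1}(z)/P_n(z)\to\zeta(z)$ uniformly on compact sets disjoint from $\spec J$; see \cite[Theorem~4.1.13]{N}.

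\begin{theorem}\label{complex}
Let \e{comp} hold. The sequence $q_nP_n$ converges to a function without zeros, uniformly on compact subsets of $\{\Im z\ge0\}\setminus\spec J$, if and only if \e{L2} holds. In this case $F=\lim F_n$ exists on the same set and satisfies \e{off}.
\end{theorem}

\begin{proof}
Assume \e{L2}, fix such a compact set, and define $\xi_n$ by \e{xi} with $u_n=P_n$. For large $n$ we have $U_n\neq0$, and
\[
t_n:=\frac{V_n}{U_n}=\frac{\zeta_nP_n-P_{n-1}}{P_n-\zeta_nP_{n-1}}\to0 .
\]
Since $\omega_n\to\zeta^2$, the recurrence gives $|t_{n+1}|\le\kappa|t_n|+C\delta_n$ with some $\kappa<1$. Thus $\{t_n\}$ is bounded in $\ell^2$ uniformly in $z$. As $U_{n+1}/U_n=1+O(\delta_n^2+\delta_n|t_n|)$, the sequence $U_n$ has a nonzero uniform limit. By \e{FU}, so does $F_n$. Finally, $F_n/(q_nP_n)\to\zeta^{-1}-\zeta=2\sqrt{z^2-1}$.

Conversely, for large $R$ the functions $q_nP_n$ extend analytically and without zeros to $|z|\ge R$, including infinity, and they are real for real $z$. By assumption, $\ln|q_nP_n|$ is bounded on $|z|=R$ uniformly in $n$. Hence every Laurent coefficient of $\ln(q_nP_n)$ is bounded in $n$.

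Let $J_n$ be the upper left $n\times n$ corner of $J$, and let $c_k=\sqrt{a_{k-1}a_k}$. Then
\[
P_n=\frac{\det(z-J_n)}{a_0\cdots a_{n-1}},\qquad-\ln\zeta_k=\frac1\pi\int_0^\pi\ln\frac{z-b_k-2c_k\cos t}{c_k}\,dt .
\]
So the coefficient of $z^{-j}$ equals $-\mathcal T_j/j$, where
\[
\mathcal T_j=\tr J_n^j-\sum_{k<n}\frac1\pi\int_0^\pi(b_k+2c_k\cos t)^j\,dt .
\]
For $j=2$ we find $\mathcal T_2=\sum_{k<n}(a_k-a_{k-1})^2+O(1)$. For $j=4$ the $k$th mean value is $b_k^4+12b_k^2c_k^2+6c_k^4$, and
\[
\tr J_n^4=\sum_{k<n}\big(b_k^4+4a_k^2(b_k^2+b_kb_{k+1}+b_{k+1}^2)+2a_k^4+4a_{k-1}^2a_k^2\big)+O(1).
\]
Therefore
\[
\mathcal T_4=\sum_{k<n}\big((a_k^2-a_{k-1}^2)^2+6b_k^2(a_k-a_{k-1})^2-2a_k^2(b_{k+1}-b_k)^2\big)+O(1).
\]
Boundedness of $\mathcal T_2$ and $\mathcal T_4$ implies \e{L2}.
\end{proof}

\begin{remark}\label{symm}
With $c_k=a_k$, as in \cite{Y}, one gets $\mathcal T_3=3\sum_{k<n}a_k^2(b_{k+1}-b_k)+O(1)$. This is unbounded for $a_k=\frac12+\frac14k^{-1/10}\cos k^{1/4}$, $b_k=k^{-1/10}\sin k^{1/4}$, $k\geq1$, although \e{LOG} holds.
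\end{remark}

\subsection{The Jost function on the cut}

For $\lambda\in(-1,1)$, the number $\mathsf k(\lambda)=|q_n(\lambda)|>0$ does not depend on $n$ when $n$ is large, locally uniformly in $\lambda$. For such $n$ we have $q_n=\mathsf ke^{-i\varphi_n}$. Writing $F_n(\lambda)=\mathsf k\varkappa_ne^{i\eta_n}$ with $\varkappa_n>0$, we obtain the exact formula
\begin{equation}\label{exact}
P_n(\lambda)=\frac{\varkappa_n(\lambda)}{\sin\theta_n}\sin\big(\varphi_n(\lambda)+\eta_n(\lambda)\big).
\end{equation}
All phases are understood modulo $2\pi$.

\begin{theorem}\label{Jost}
Let \e{comp} and \e{L2} hold. For almost every $\lambda\in(-1,1)$, the limit $F(\lambda+i0)=:\mathsf k(\lambda)\varkappa(\lambda)e^{i\eta(\lambda)}$, $\varkappa>0$, exists and is not zero. Moreover, $F_n(\lambda)\to F(\lambda+i0)$ in measure, and
\begin{equation}\label{weight}
w(\lambda)=\frac2\pi\sqrt{1-\lambda^2}\,\varkappa(\lambda)^{-2}\quad\text{almost everywhere.}
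\end{equation}
\end{theorem}

\begin{proof}
It suffices to work on an interval $I$ as in Sect.~2.2. Every increasing sequence of indices contains a subsequence $m_k$ to which Lemma~\ref{subseq} applies. By \e{FU}, $F_{m_k}$ converges uniformly on $[\lambda,\lambda+id]$ for almost every $\lambda$. Hence $F(\lambda+i0)$ exists and equals $\lim F_{m_k}(\lambda)\ne0$. This also proves the convergence in measure.

Let $\widetilde P_n$ be the solution of \e{rec} with $\widetilde P_{-1}=-2$, $\widetilde P_0=0$, and define $\widetilde F_n$ accordingly. By Markov's theorem, $\widetilde P_n/P_n\to\int(z-t)^{-1}d\rho(t)$ for $\Im z>0$. Thus $\widetilde F_n/F_n$ has the same limit. Applying Lemma~\ref{subseq} to $\widetilde P_n$ as well, we find that
\[
-\pi w(\lambda)=\lim_{k\to\infty}\Im\big(\widetilde F_{m_k}(\lambda)/F_{m_k}(\lambda)\big)\quad\text{almost everywhere.}
\]
The Wronskian identity $a_{n-1}(P_{n-1}\widetilde P_n-P_n\widetilde P_{n-1})=1$ gives $\Im(\widetilde F_n\overline{F_n})=-\mathsf k^2\sin\theta_n/a_{n-1}$ for large $n$. This yields \e{weight}.
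\end{proof}

\subsection{Asymptotics on the continuous spectrum}

Now we put together the results obtained.

\begin{theorem}\label{main}
Let \e{comp} and \e{L2} hold. For almost every $\lambda\in(-1,1)$, all solutions of \e{rec} with $z=\lambda$ are bounded, and
\[
P_n(\lambda)=(2/\pi)^{1/2}(1-\lambda^2)^{-1/4}w(\lambda)^{-1/2}\sin\big(\varphi_n(\lambda)+\eta_n(\lambda)\big)+o(1).
\]
Here $\eta_{n+1}(\lambda)-\eta_n(\lambda)\to0$ for every $\lambda\in(-1,1)$, and $\eta_n\to\eta$ in measure.
\end{theorem}

\begin{proof}
Corollary~\ref{ampl}, applied to $P_n$ and $\widetilde P_n$, shows that both sequences are bounded and that $\varkappa_n$ converges almost everywhere. By Theorem~\ref{Jost}, the limit is $\varkappa$, and $\eta_n\to\eta$ in measure. It remains to use \e{exact}, \e{weight} and $U_{n+1}/U_n=1+O(\delta_n)$.
\end{proof}

\begin{theorem}\label{mean}
Let \e{comp} and \e{L2} hold. Then \e{on} is true with a remainder that tends to zero in $L^2((-1,1);w\,d\lambda)$.
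\end{theorem}

\begin{proof}
The functions $q_n^2$ are analytic in the upper half-plane, are bounded by $1$, and tend to zero there. By Cauchy's theorem, their integrals over real intervals tend to zero. Hence $e^{-2i\varphi_n}\to0$ in the weak-$*$ topology of $L^\infty(-1,1)$. It follows that the $L^2(-1,1)$ norms of
\[
h_n=(2/\pi)^{1/2}(1-\lambda^2)^{-1/4}\sin(\varphi_n+\eta)
\]
tend to $1$. On the other hand, $\|w^{1/2}P_n\|\le1$. The differences $f_n=w^{1/2}P_n-h_n$ are bounded in $L^2$ and tend to zero in measure, so $|f_n|\to0$ weakly. Since $|h_n|$ is dominated by a fixed function in $L^2$, we get $(f_n,h_n)\to0$. Thus
\[
\|f_n\|^2=\|w^{1/2}P_n\|^2-\|h_n\|^2-2(f_n,h_n)\le o(1).\qedhere
\]
\end{proof}

\begin{theorem}\label{phase}
Let \e{comp} and \e{LOG} hold. Then \e{on} is true for almost every $\lambda\in(-1,1)$.
\end{theorem}

\begin{proof}
By Corollary~\ref{conv} and \e{FU}, $F_n(\lambda)$ converges almost everywhere. By Theorem~\ref{Jost}, the limit is $F(\lambda+i0)$. Now use \e{exact} and \e{weight}.
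\end{proof}

\subsection{Polynomials on the unit circle}

Let $\phi_n$ be the orthonormal polynomials of a probability measure $\mu$ on the unit circle. Denote by $\phi_n^*$ the reversed polynomials and by $\alpha_n$ the Verblunsky coefficients. The Szeg\H{o} recurrence says that $\xi_n=(\phi_n^*(e^{iz}),e^{iz}\phi_n(e^{iz}))^\top$ satisfies $\xi_{n+1}=G_n\xi_n$, where $G_n$ is given by \e{G} with $\gamma_n=-\alpha_n$ and $\omega_n=e^{iz}$. Conditions \e{ax} hold near every real point, with $\delta_n=|\alpha_n|$.

If $\{\alpha_n\}\in\ell^2$, then by Szeg\H{o}'s theorem $\phi_n^*\to D_\mu^{-1}$ in measure \cite[Ch.~2]{S}. Here $D_\mu$ is the Szeg\H{o} function, so that $|D_\mu|^2$ is the density of $\mu$ with respect to the normalized Lebesgue measure.

\begin{corollary}\label{circle}
If $\{\alpha_n\}\in\ell^2$, then $|\phi_n|\to|D_\mu|^{-1}$ almost everywhere on the circle, and the reflection coefficients $r_{0,n}$ converge almost everywhere. If $\sum|\alpha_n|^2\ln n<\infty$, then $\phi_n^*\to D_\mu^{-1}$ almost everywhere.
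\end{corollary}

\begin{proof}
The assertions about $\phi_n$ follow from Corollaries~\ref{ampl} and~\ref{conv}. For real $z$, the row $(1,r_{0,n})$ is proportional to $(1,r_{m,n})G_{0,m}$, and $G_{0,m}\in U(1,1)$. So the pseudohyperbolic distance between $r_{0,n}$ and $r_{0,m}$ equals $|r_{m,n}|=|s_{m,n}|$. By Theorem~\ref{max}, $r_{0,n}$ is a Cauchy sequence almost everywhere.
\end{proof}

\section{Optimality of the logarithm}

Here we show that the weight in \e{LOG} cannot be decreased. Let $a_n=1/2$ and $\lambda=\cos\theta$. The numbers $\mathsf u_n=e^{-in\theta}(e^{i\theta}P_n-P_{n-1})$ are not zero, and by \e{rec}
\begin{equation}\label{Pr}
\mathsf u_{n+1}=\mathsf u_n+\frac{ib_n}{\sin\theta}\big(\mathsf u_n-e^{-2in\theta}\,\overline{\mathsf u_n}\big).
\end{equation}

\subsection{A single wave packet}

Constants in this section depend on a parameter $\alpha>0$.

\begin{lemma}\label{packet}
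Let $\theta,\vartheta\in[\alpha,\pi/2-\alpha]$, $0<\beta\le1$, and
\[
b_{n+k}=\pm2\beta L^{-1}\sin(\pi k/L)\cos2k\vartheta,\qquad0\le k<L,
\]
with a fixed sign. If $D=L(\theta-\vartheta)\ge1$, then
\[
\frac{\mathsf u_{n+L}}{\mathsf u_n}=1-\frac{i\beta^2}{4D\sin^2\theta}+O\Big(\frac\beta{D^2}+\frac{\beta^3}D+\frac\beta L\Big).
\]
\end{lemma}

\begin{proof}
Write the $k$th step of \e{Pr} as $\mathsf u\mapsto\mathsf u+\mathcal A_k\mathsf u$, where $\mathcal A_k\mathsf u=g_k\mathsf u+(f_k+\tilde f_k)\bar{\mathsf u}$, $g_k=ib_{n+k}/\sin\theta$, and
\[
f_k=\frac{\kappa\beta}{L\sin\theta}\sin(\pi k/L)\,t^{-k},\qquad t=e^{2i(\theta-\vartheta)},\quad|\kappa|=1 .
\]
The term $\tilde f_k$ has the same form with $\theta+\vartheta$ in place of $\theta-\vartheta$. We have $\sum\|\mathcal A_k\|\le C\beta$. By Abel summation, sums of $g_k$ and of $\tilde f_k$ over intervals of indices are $O(\beta/L)$. Two Abel summations give
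\begin{equation}\label{abel}
\sum_{j<k}\overline{f_j}=\frac{\overline{f_k}}{t-1}+O(\beta/D^2),\qquad0\le k\le L .
\end{equation}
Here $(t-1)^{-1}=L/(2iD)+O(1)$. In particular, $\|\sum_{j<k}\mathcal A_j\|\le C\beta/D$.

Expand the product of the real-linear maps $1+\mathcal A_k$. Since $f_L=0$, the terms of first order add up to $O(\beta/D^2+\beta/L)$. The terms of order at least three add up to $O(\beta^3/D)$, as one sees by summing over the least index first. The terms of second order that contain $g$ or $\tilde f$ add up to $O(\beta^2/L)$. By \e{abel}, the remaining ones give multiplication by
\[
\sum_{j<k<L}f_k\overline{f_j}=\frac{\sum|f_k|^2}{t-1}+O\Big(\frac{\beta^2}{D^2}\Big)=\frac{\beta^2}{4iD\sin^2\theta}+O\Big(\frac{\beta^2}{D^2}+\frac{\beta^2}L\Big).\qedhere
\]
\end{proof}

\subsection{The counterexample}

We now place many packets one after another.

\begin{theorem}\label{sharp}
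Let $W_n>0$ be nondecreasing and $\liminf W_n/\ln n=0$. There are $b_n\to0$ with $\sum W_n|b_{n+1}-b_n|^2<\infty$ such that, for $a_n=1/2$ and every $\lambda\in(-1,1)\setminus\{0\}$, no relation
\begin{equation}\label{false}
P_n(\lambda)=\mathsf a\sin(\varphi_n(\lambda)+\mathsf b)+o(1)
\end{equation}
with real constants $\mathsf a\ne0$ and $\mathsf b$ holds.
\end{theorem}

\begin{proof}
Given $\alpha$ and a large $L$, put $\beta=(\ln L)^{-1/2}$. Form a block of consecutive packets with the frequencies $\vartheta=j/L\in[\alpha,\pi/2-\alpha]$, $j\in\mathbb Z$, taken in increasing order. The block contains at most $2L$ packets, and its length is at most $2L^2$. On it $\sum b_n^2\le8\beta^2$, and all partial sums of $b_n$ are $O(\beta)$.

Let $\theta\in[2\alpha,\pi/2-2\alpha]$. The packets with $D\ge1$ come first. Their values of $D$ decrease in steps of $1$, and $\sum D^{-1}=\ln L+O(1)$. The remainders in Lemma~\ref{packet} therefore add up to $O(\beta+\beta^3\ln L)=O(\beta)$. The partial sums of $\beta^2/(4D\sin^2\theta)$ grow from $0$ to at least $1/4-O(\beta)$ in steps $O(\beta)$. Hence there are indices $n'<n''$ in the block such that
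\begin{equation}\label{jump}
\mathsf u_{n''}/\mathsf u_{n'}=e^{-i/4}+O(\beta).
\end{equation}

For each $p\ge3$, take $\alpha=1/p$ and $L=\lfloor\sqrt{N_p}/3\rfloor$, and place the corresponding block inside $[N_p/2,N_p]$. Set $b_n=0$ outside the blocks. We choose $N_p>2N_{p-1}$ in such a way that $W_{N_p}/\ln L$ and all the terms $O(\beta)$ above are at most $2^{-p}$. Then $\sum W_nb_n^2<\infty$, and so $\sum W_n|b_{n+1}-b_n|^2<\infty$. The series $\sum b_n$ and $\sum b_n^2$ converge. Since $\theta_n=\theta+b_n/\sin\theta+O(b_n^2)$, the difference $\varphi_n-n\theta$ has a finite limit.

Thus \e{false} would imply that $\mathsf u_n$ has a nonzero limit. For $\theta\in(0,\pi/2)$ this contradicts \e{jump}. For $\theta\in(\pi/2,\pi)$, note that $(-1)^nP_n(-\lambda)$ are the polynomials with the coefficients $-b_n$, and that Lemma~\ref{packet} holds for both signs.
\end{proof}

\end{document}
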